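# Exponential Trapping of Langevin Dynamics at the Threshold of Pure Spherical Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that randomly initialized Langevin dynamics for the pure spherical $p$-spin model, at any fixed positive temperature below the dynamical transition, reaches the Cugliandolo–Kurchan threshold energy and stays there for time $e^{cN}$. The main step is a sharp lower bound on the entropy of any first-order algorithm. This bound also establishes Edwards' hypothesis for the model on the exponential scale.

## 1. Introduction

Fix $p\ge3$. Let $T$ be a symmetric $p$-tensor whose coordinates in an orthonormal basis of $\mathrm{Sym}^p\mathbb R^N$ are IID $\mathcal N(0,1/N)$, and set
$$h(x)=\langle T,x^{\otimes p}\rangle,\qquad \xi(q)=q^p,\qquad \omega(q)=\sqrt{\xi''(q)}.$$
Then $Nh$ is the pure $p$-spin Hamiltonian on the unit sphere $\mathbb S$. We write $dx$ for the uniform probability measure on $\mathbb S$. We study the Langevin dynamics
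$$dx_t=\big(\beta\nabla_{\rm sp}h(x_t)-\tfrac{N-1}{N}x_t\big)dt+\sqrt{2/N}\,P^\perp_{x_t}dB_t,\qquad x_0\sim dx,\tag{1.1}$$
which is reversible for $e^{N\beta h}dx$. Define
$$\beta_d=\sqrt{\frac{(p-1)^{p-1}}{p(p-2)^{p-2}}},\qquad E_\infty=2\sqrt{\frac{p-1}p},\qquad \Sigma=\frac12\log(p-1)-\frac{p-2}p .$$

Cugliandolo and Kurchan [CK93], following [CHS93], predicted that for $\beta>\beta_d$ the energy converges to a threshold $E_{\rm th}(\beta)$. This is the energy of the metastable states surrounding the marginally stable critical points, those with $h\approx E_\infty$. The expected number of such points is $e^{N\Sigma+o(N)}$ [ABČ13].

Two further beliefs accompany this prediction. The first is that passing the threshold takes exponential time. The second is that the dynamics samples threshold states uniformly, a mean-field form of Edwards' hypothesis [EO89, FV00, FZ23].

Rigorous upper bounds on the energy from a random start concern bounded times. The limiting equations were derived in [BDG06], and energy bounds in [BGJ20, GJW20]. The closest result is due to Sellke [Sel23], who showed that the energy at large constant times tends to $E_\infty$ as $\beta\to\infty$. His lower bound lasts for exponential time. His upper bound uses hardness for Lipschitz algorithms [HS21, HS23] and requires a time horizon independent of $N$. Exponential slowness is known for worst-case and stationary starts [GJ19, AMS23, Bad26], but these results do not say which states a random start can find.

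We prove the prediction of [CK93] for the energy at every $\beta>\beta_d$, together with both beliefs.

### 1.1. Statement of Results

Fix $\beta>\beta_d$. For $q\in[0,1)$ let
$$E(q)=\beta(1-q^{p-1})+\frac{q}{p\beta(1-q)},\qquad z(q)=\beta\omega(q)(1-q).$$
The function $z$ is unimodal and $E'$ has the sign of $1-z$. At $q_d=\frac{p-2}{p-1}$ we have $z(q_d)>1$ and $E(q_d)<E(0)$. Hence $E$ has a unique minimizer $q_*>q_d$, which is the larger root of $z=1$. The threshold energy is $E_{\rm th}=E(q_*)$. It is less than $E_\infty$ and tends to $E_\infty$ as $\beta\to\infty$.

**Theorem 1.1.** *For every $p\ge3$, $\beta>\beta_d$ and $\varepsilon>0$ there are $t_0,c>0$ such that*
$$\lim_{N\to\infty}\mathbb P\Big[\sup_{t_0\le t\le e^{cN}}|h(x_t)-E_{\rm th}|\le\varepsilon\Big]=1 .$$

A *first-order algorithm* is a recursion
$$x_j=\sum_{i<j}\big(a_{ji}x_i+b_{ji}\nabla h(x_i)\big)+\sigma_jg_j,\qquad 1\le j\le n,$$
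with output $x_n$. The $g_j\sim\mathcal N(0,I/N)$ are independent, and neither $n$ nor the coefficients depend on $N$.

**Theorem 1.2.** *For every $\varepsilon>0$ there is $\delta=\delta(p,\varepsilon)>0$ such that for every first-order algorithm, and all $T$-measurable sets $\mathcal B\subset\mathbb R^N$ with $|\mathcal B|\le e^{N(\Sigma-\varepsilon)}$,*
$$\lim_{N\to\infty}\mathbb P\big[|x_n|\ge1/2,\ \mathrm{dist}(x_n,\mathcal B)\le\delta\big]=0 .$$

Since $\delta$ does not depend on the algorithm, the theorem passes to limits in probability. These include gradient flow and (1.1) at any fixed time.

Let $\mathcal T_\eta$ be the set of $\sigma\in\mathbb S$ with $|h(\sigma)-E_\infty|\le\eta$ and $|\nabla_{\rm sp}h(\sigma)|\le\eta$. The next statement is Edwards' hypothesis: the basin of the output has the volume it would have if all threshold states were equally likely.

**Corollary 1.3.** *For every $\varepsilon>0$ and all small $\delta>0$ there is $\eta>0$ with the following property. Suppose the output $x$ of a first-order algorithm is within $\eta$ of $\mathcal T_\eta$ with probability $1-o(1)$. Let $x'$ be the output of an independent run on the same $T$. Then with probability $1-o(1)$,*
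$$e^{-N(\Sigma+\varepsilon)}\le\mathbb P\big[|x'-x|\le\delta\mid T,x\big]\le e^{-N(\Sigma-\varepsilon)} .$$

By [Sel23], discretized low-temperature Langevin dynamics satisfies the hypothesis. In particular the constant $\Sigma$ in Theorem 1.2 is optimal.

### 1.2. Discussion

A random start is far from equilibrium, so a bottleneck for the Gibbs measure need not stop it. The bottleneck we use is only slightly lighter than the set of *all* threshold states. It is therefore useless unless the dynamics spreads over these states with the exact exponent $\Sigma$. This is why Theorem 1.1 requires Theorem 1.2.

Our constant $c$ is not explicit, and Theorem 1.1 does not cover $\beta=\infty$. Homogeneity of $h$ is used throughout; mixed models are expected to behave differently [FFR20].

#### Discussion of Proof Technique

For Theorem 1.2 we observe the output through a Gaussian channel and study posterior replicas of the entire run. We use pinning [Eld20], a many-replica first moment in the spirit of Subag [Sub18], and response variables as in [MSR73]. The resulting potential is monotone along state evolution, as in coding theory [YJNP14]. The new point is that homogeneity forces the potential to be at least $\Sigma$ on a surface which state evolution must cross.

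For Theorem 1.1 we derive a form of Biroli's dynamical TAP equation [Bir99] that holds from every starting point. We combine it with a pathwise version of the principle that entropy production controls violations of the fluctuation–dissipation relation [CDK97].

We also use two ideas about *wells*, meaning approximate critical points whose bulk Hessian spectrum is strictly negative. Huang and Sellke [HS25] showed that finding wells is incompatible with continuous dependence on the noise. Sellke [Sel25] followed a moving well by supplying its few outlier Hessian directions. Here we build a subspace that is closed under gradients and outlier directions, and show that the wells visited by the dynamics cannot leave it.

### 1.3. From Entropy to Trapping

Put $v_*=1-\xi(q_*)-(1-q_*)\xi'(q_*)$. The relation $z(q_*)=1$ gives $E_{\rm th}=q_*^{p/2}E_\infty+\beta v_*$. The free energy of one threshold state is
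$$f_*=\beta q_*^{p/2}E_\infty+\tfrac12\log(1-q_*)+\tfrac12\beta^2v_*,$$
and the free energy of all of them is $F=f_*+\Sigma$.

Let $A_\eta$ be the set of $x\in\mathbb S$ such that $|h(x)-E_{\rm th}|\le\eta$ and $|\langle\sigma,x\rangle-\sqrt{q_*}|\le\eta$ for some $\sigma\in\mathcal T_\eta$. Let $\mathcal G$ be the high-probability event of Proposition 2.1 below. Write $\mathbb P_x$ for the law of the dynamics started at $x$, and define a stationary measure on pairs consisting of $T$ and a path:
$$\mathbb M(\cdot)=\mathbb E\Big[1_{\mathcal G}\int e^{N(\beta h(x)-F)}\,\mathbb P_x(\cdot)\,dx\Big].$$

**Proposition 1.4.** *For all $c,\alpha>0$ and large $N$, there are a time $t_1=O_{c,\alpha}(1)$ and an event $\mathcal E$ of probability at least $1-\alpha$ such that*
$$\mathbb P[\mathcal E,\ x_{t_1}\in dx\mid T]\le1_{\mathcal G}1_{A_c}(x)\,e^{N(\beta h(x)-F+c/2)}dx .$$
*The event $\mathcal E$ is determined by $T$ and the path up to time $t_1$.*

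**Proposition 1.5.** *For every $\varepsilon>0$ there is $c>0$ such that for large $N$,*
$$\mathbb M\Big(x_0\in A_c,\ \sup_{1/c\le t\le e^{cN}}|h(x_t)-E_{\rm th}|>\varepsilon\Big)\le e^{-cN}.$$

*Proof of Theorem 1.1.* By the two propositions and the Markov property, $|h(x_t)-E_{\rm th}|\le\varepsilon$ on $[t_1+1/c,e^{cN}]$ with probability at least $1-\alpha-e^{-cN/2}$. Let $t_0$ be an upper bound for $t_1+1/c$ when $\alpha=1/2$.

On bounded intervals $h(x_t)$ is asymptotically deterministic, by Lemma 2.2(b). So the bound with $2\varepsilon$ holds on every fixed $[t_0,t']$ with probability $1-o(1)$. Now let $\alpha\to0$, noting that $c$ does not depend on $\alpha$. ∎

## 2. Technical Preliminaries

We write $\mathrm{tr}=N^{-1}\mathrm{Tr}$, and square brackets denote tensor contraction. Implicit constants may depend on $p$ and $\beta$. The first three statements of this section are proved in Section 6.

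### 2.1. Uniform Estimates

For $a=u_1\otimes\dots\otimes u_{p-2}$ with $|u_i|\le2$, let $M(a)=p(p-1)T[a,\cdot,\cdot]$. Thus $\nabla^2h(x)=M(x^{\otimes(p-2)})$.

**Proposition 2.1.** *There are events $\mathcal G=\mathcal G_N$ of probability $1-o(1)$ on which the following hold uniformly.*

- **(G1)** $\|T\|_{\rm op}\le C_0$.
- **(G2)** *For each fixed $k\ge0$ and all $M_i=M(a_i)$,*
$$\mathrm{tr}(M_0\cdots M_k)=p(p-1)\sum_{i=1}^k\langle\mathrm{Sym}\,a_0,a_i\rangle\,\mathrm{tr}(M_1\cdots M_{i-1})\,\mathrm{tr}(M_{i+1}\cdots M_k)+o(1).$$
- **(G3)** *For each $\varepsilon>0$ there is $k$ such that, for large $N$ and all $|x|\le2$, at most $k$ eigenvalues of $\nabla^2h(x)$ exceed $2\omega(|x|^2)+\varepsilon$.*

### 2.2. Limit Paths

For use in Section 4, we allow the potential $\beta h+\langle y,\cdot\rangle$ with $|y|=O(1)$. Elsewhere $y=0$. Set $\mu(x)=1+p\beta h(x)+\langle y,x\rangle$. Let $\tilde x$ solve
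$$d\tilde x_t=\big(\beta\nabla h(\tilde x_t)+y-\mu(\tilde x_t)\tilde x_t\big)dt+\sqrt{2/N}\,dB_t,$$
with the drift cut off smoothly outside the ball of radius $3/2$. Put $\Phi_u(x)=\mathbb E_x\tilde x_u$.

**Lemma 2.2.** *(a) For $\tau,\varepsilon>0$ there is $c>0$ such that, for large $N$, $T\in\mathcal G$, $x\in\mathbb S$ and every $1$-Lipschitz $\Psi$ on $C([0,\tau];\mathbb R^N)$,*
$$\mathbb P_x\big[|\Psi(x_\cdot)-\mathbb E_x\Psi(\tilde x_\cdot)|>\varepsilon\big]\le e^{-cN}.$$

*(b) For (1.1), along subsequences, $h(x_t)$ converges in probability to a deterministic function, locally uniformly. For bounded $t$ and $u$, the vector $v=\Phi_u(x_t)$ can be approximated in probability by first-order algorithms, and $h(v)\le E_\infty|v|^p+o_{\mathbb P}(1)$.*

Along a trajectory, for $a\le s\le t$, define
$$\mu_t=\mu(x_t),\qquad x^a_t=\Phi_{t-a}(x_a),\qquad C(t,s)=\langle x_t,x_s\rangle,\qquad C^a(t,s)=\langle x^a_t,x^a_s\rangle .$$
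Thus $x_t^a$ is the prediction of $x_t$ made at time $a$. Let $R(t,s)=\mathrm{tr}\,J(t,s)$, where $\partial_tJ=(\beta\nabla^2h(x_t)-\mu_t)J$ and $J(s,s)=I$.

Consider a sequence of realizations with $T\in\mathcal G$, on horizons $[0,t_N^*]$ with $t_N^*=e^{o(N)}$. We call it *typical* if the estimate in Lemma 2.2(a) holds with error $o(1)$ from every starting time in $k^{-1}\mathbb Z$. This is required for each $k$, and for each of the countably many functionals used in the proof of Lemma 2.3. These functionals may depend on the past.

Typicality means avoiding countably many exponentially unlikely events, each for large $N$. By diagonalization, any sequence of events of probability $e^{-o(N)}$ within $\mathcal G$ contains a typical sequence.

Fix a nonprincipal ultrafilter. Let $\mathcal H$ be the ultraproduct of the spaces $\mathbb R^N$, that is, the Hilbert space of bounded sequences modulo null sequences. By (G1), $h$ defines a continuous polynomial on $\mathcal H$. Limits of deterministic sequences are taken along the ultrafilter.

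Given times $t_N$ with $t_N^*-t_N\to\infty$, shift time by $t_N$ and take limits of the quantities above. This gives the *limit path at $t_N$*. It is defined on $[0,\infty)$, and on all of $\mathbb R$ if $t_N\to\infty$.

**Lemma 2.3.** *In a limit path of a typical sequence, $x_t^a$ and $R$ are jointly continuous, and for $a\le s\le t$,*
$$\partial_tR(t,s)=-\mu_tR(t,s)+\beta^2\int_s^t\xi''(C(t,u))R(t,u)R(u,s)\,du,\tag{2.1}$$
$$\partial_tx_t^a=\beta\nabla h(x^a_t)+y-\mu_tx_t^a+\beta^2\int_a^t\big[\xi''(C(t,u))-\xi''(C^a(t,u))\big]R(t,u)\,x_u^a\,du,\tag{2.2}$$
$$C(t,s)-C^a(t,s)=2\int_a^sR(t,u)\,du+O_{t-a}\big((s-a)^2\big).\tag{2.3}$$
*Moreover $w=x^s_t-x^a_t$ is orthogonal to $\nabla h(x^a_t)$ and to every $x^{a'}_u$ with $a'\le a$, and*
$$\langle w,\nabla^2h(x_t^a)w\rangle\le2\omega(|x_t^a|^2)\,|w|^2 .\tag{2.4}$$

### 2.3. Calm Paths and Settled Times

A time $a\in k^{-1}\mathbb Z$ with $a\ge k$ is *$k$-irregular* if, for some $u,u'\in[0,k]$,
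$$|\mu_{a-u}-\mathbb E_{x_a}\mu(\tilde x_u)|+|\langle x_{a-u}-\Phi_u(x_a),\Phi_{u'}(x_a)\rangle|>1/k .$$
Under $\mathbb M$, given the path after time $a$, the process $u\mapsto x_{a-u}$ is Langevin dynamics started at $x_a$. By Lemma 2.2(a) and a discretization of $(u,u')$,
$$\mathbb M\big(a\text{ is $k$-irregular}\mid T,(x_t)_{t\ge a}\big)\le e^{-c_kN}.\tag{2.5}$$

The total mass of $\mathbb M$ is $e^{O(N)}$. Apply (2.5) to disjoint windows and take a union bound over their positions. This gives a constant $m_k$ such that having more than $m_k$ times that are $k$-irregular in $[0,t_N^*]$ has exponentially small $\mathbb M$-mass. The same holds for (1.1) on $\mathcal G$, since its law is at most $e^{O(N)}\mathbb M$.

A limit path at $t_N\to\infty$ is *calm* if, for every $k$, the distance from $t_N$ to the $k$-irregular times tends to infinity.

**Lemma 2.4.** *In a calm path, $\mu$ is constant and*
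$$C(t,s)=C(t-s),\qquad R=-C',\qquad C^a(t,s)=C(t+s-2a).$$
*The function $C$ decreases to a limit $q\in[q_*,1)$, and*
$$\mu=\frac1{1-q}+\beta^2\big(\xi'(1)-\xi'(q)\big)=1+p\beta E(q).\tag{2.6}$$

*Proof.* Calmness, typicality and continuity give $\mu_{a-u}=\mu_{a+u}$ and $C(t,a-u)=C^a(t,a+u)$ for all $a\le t$ and $u\ge0$. So $\mu$ is constant, and (2.3) gives $\partial_sC=R$.

Together with (2.1), this is a Volterra system with constant coefficients. By Gronwall's inequality its solution is unique, and hence translation invariant. Since $C(2u)=|x^{t-u}_t|^2$, the orthogonality in Lemma 2.3 shows that $C$ is nonnegative and nonincreasing. Its limit $q$ is less than $1$ because $R(0)=1$.

Integrating (2.1) over $[0,\infty)$ gives (2.6). Integrating only up to a time $\tau$, and writing $q'=C(\tau)$, gives
$$-1\le R(\tau)-1\le-\mu(1-q')+\beta^2\big(\xi'(1)-\xi'(q')\big)(1-q').$$
Thus $E(q)\le E(q')$ for all $q'\in(q,1)$, which forces $q\ge q_*$. ∎

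Now let $y=0$. Define $q_t\in[q_*,1)$ by $E(q_t)=\max(h(x_t),E_{\rm th})$. It is bounded away from $1$. Given $L\ge1$, define the *center* $c_t=x_t^{t-L}$, and put $\lambda(q)=(1+z(q)^2)/(1-q)$.

A time $t\ge2L$ is *$(\eta,L)$-settled* if the following hold up to errors of size $\eta$, where $q=q_t$:
$$h(x_t)=E(q),\qquad|c_t|^2=\langle c_t,x_t\rangle=q,\qquad\beta\nabla h(c_t)=\lambda(q)c_t,$$
$$q_u=q\ \text{ and }\ c_u=c_t\ \text{ for all }u\in[t-L,t],\qquad\int_{t-L}^t|R(t,u)|\,du=1-q,$$
$$\beta^2\int_{t-L}^t|\xi''(C(t,u))-\xi''(q)|\,|R(t,u)|\,du=\mu_t-\lambda(q).$$
At a settled time, Euler's identity gives
$$h(c_t/|c_t|)=\tfrac12E_\infty\big(z(q_t)+z(q_t)^{-1}\big)+O(\eta).\tag{2.7}$$

**Lemma 2.5.** *Fix $\eta>0$ and $L\ge L_0(\eta)$. Suppose a typical sequence has, for each $k$, boundedly many $k$-irregular times. Then its unsettled times are covered by boundedly many unit intervals.*

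*Proof.* Otherwise, diagonalization produces unsettled times at which the limit path is calm. So it suffices to verify the definition, with error $\eta/2$, in calm paths.

The solution $C$ of the Volterra system depends continuously on $\mu$. The derivations of (2.6) and of $q\ge q_*$ apply to limits of such solutions. Hence $q$ is continuous on a compact set of values of $\mu$. By Dini's theorem, $C(\tau)\downarrow q$ uniformly over calm paths.

All the conditions except the gradient equation now follow from Lemma 2.4 when $L$ is large. For the gradient equation, integrate (2.2) over $[t,t+1]$ with $a=t-L$, and use $|x_u^a-x_t^a|^2\le2\big(C(2\min(u,t)-2a)-q\big)$. ∎

## 3. Proof of Theorem 1.2 via Posterior Replicas

### 3.1. A Fixed Point Equation

Let $\delta\le1/4$. We can make every $\sigma_j$ nonzero while moving the output by at most $\delta$ with high probability. By homogeneity, we can then rescale the iterates so that $\sigma_j=1$.

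Write $X=(x_1,\dots,x_n)$, $G=(g_1,\dots,g_n)$ and $\mathbf X=(X,G)\in\mathbb R^{N\times2n}$. The output is $\mathbf Xe$ for a vector $e$ supported on the $X$ block.

The norm of $\mathbf X$, and the operator norms of its derivatives in $(T,G)$, have bounded moments. By the Gaussian Poincaré inequality, along a subsequence,
$$\mathbf X^\top\mathbf X\to\mathbf Q+\mathbf E,\qquad\mathbf E=\mathrm{diag}(0,I_n),$$
with $\mathbf Q$ deterministic. Here $\mathbf Q_{GG}=0$ and $\mathbf Q_{XG}$ is unit lower triangular. So $|\det\mathbf Q|=1$, and $\mathbf Q$ has $n$ positive and $n$ negative eigenvalues. We may assume $e^\top\mathbf Qe\ge1/16$, since otherwise the output is too short.

Define $w\in\mathrm{Sym}^p\mathbb R^{2n}$ by
$$W(\mathbf X):=\mathbf X^{\otimes p}w=p\sum_{i<j}b_{ji}\,\mathrm{Sym}\big(g_j\otimes x_i^{\otimes(p-1)}\big).$$
Put $\mathsf H(\mathbf X)=\langle T,W(\mathbf X)\rangle$ and $\zeta(M)=\langle w,M^{\otimes p}w\rangle$. We use three facts about $\zeta$.

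- Its gradient $\zeta'$ is order preserving on positive semidefinite matrices, and $\mathrm{Tr}\,M\zeta'(M)=p\zeta(M)$.
- It is affine in $M_{GG}$, with $\zeta'(M)_{GG}=b\,\xi'(M_{XX})\,b^\top$. Here $\xi'$ acts entrywise.
- We have $\zeta(\mathbf Q)=0$, since a nonzero term would require $j\le i'<j'\le i<j$.

Let $\mathsf L=I-a^\top$. Given $T$, the noise $G=X\mathsf L-\nabla_G\mathsf H$ is a function of $X$, and $X$ has density $(N/2\pi)^{nN/2}e^{-N|G|^2/2}$.

Set $s=16(p-2)$. We observe $\mathcal Y=(Y,Y')$, where $Y=\sqrt s\,\mathbf Xe+g$ and $Y'=\sqrt{\epsilon_N}\,\mathbf X+\mathbf g$. The entries of $g$ and $\mathbf g$ are independent $\mathcal N(0,1/N)$ variables.

The derivative of $\mathbb E\,\mathrm{Tr}\,\mathrm{Cov}(\mathbf X\mid T,\mathcal Y)$ in $\epsilon_N$ equals $-N\,\mathbb E\|\mathrm{Cov}(\mathbf X\mid T,\mathcal Y)\|_F^2$. So we can choose $\epsilon_N\le N^{-1/2}$ with
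$$\mathbb E\|\mathrm{Cov}(\mathbf X\mid T,\mathcal Y)\|_F^2\to0.\tag{3.1}$$

Let $\mathbf X^1,\mathbf X^2,\dots$ be conditionally independent posterior samples, with conditional mean $\bar{\mathbf X}$. Put $\mathbf P=\bar{\mathbf X}^\top\bar{\mathbf X}$, which may be random. By (3.1), $\mathbf X^{a\top}\mathbf X^b\approx\mathbf P$ for $a\ne b$. Here and below, $\approx$ means that the difference tends to zero in probability.

**Lemma 3.1.** *Let $v_l=\mathbf X^{a_l}u_l$ for $1\le l\le p$, where $a_l\le k$ and $u_l\in\mathbb R^{2n}$ are fixed. Let $M_{aa}=\mathbf Q$, and $M_{ab}=\mathbf P$ for $a\ne b$. Then*
$$T[v_1,\dots,v_p]\approx\sum_{a=1}^k\Big\langle w,\bigotimes_lM_{aa_l}u_l\Big\rangle-(k-1)\Big\langle w,\bigotimes_l\mathbf Pu_l\Big\rangle .$$

*Proof.* The density of $(T,\mathcal Y,X^1,\dots,X^k)$ is
$$\mathsf p(T)\prod_a\mathsf p(X^a,\mathcal Y\mid T)\big/\mathsf p(\mathcal Y\mid T)^{k-1}.$$
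Its logarithmic gradient in $T$ is $-NS$, where
$$S=T-\sum_aW(\mathbf X^a)+(k-1)\,\mathbb E[W(\mathbf X)\mid T,\mathcal Y],$$
up to a term of size $O(N\sqrt{\epsilon_N})$ coming from $Y'$.

Regard $V=\mathrm{Sym}(v_1\otimes\dots\otimes v_p)$ as a vector field in $T$, and let $\varrho=\langle S,V\rangle-N^{-1}\mathrm{div}\,V$. Integration by parts gives $\mathbb E\varrho^2=N^{-1}\mathbb E\,\partial_V\varrho+o(1)$.

The only term of order $N$ in $\partial_V\varrho$ comes from differentiating the conditional expectation. Up to $o(N)$, it equals $(k-1)N$ times the conditional variance of $\langle W(\mathbf X^{k+1}),V\rangle$ over the fresh replica. This variance is $o(1)$ by (3.1). Hence $\varrho\approx0$.

The field $V$ depends on $T$ only through the noise columns. A slot $l$ containing $g^a_j$ contributes
$$-\sum_ib_{ji}\prod_{l'\ne l}\langle x_i^a,v_{l'}\rangle+O(1/N)$$
to $N^{-1}\mathrm{div}\,V$. This cancels exactly the contribution of $\mathbf E$ to $\langle W(\mathbf X^a),V\rangle$. ∎

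Let $\mathcal P$ be the compact set of matrices $0\preceq\mathbf P\preceq\mathbf Q+\mathbf E$ satisfying
$$(\mathbf Q-\mathbf P)(\mathbf Q^{-1}+\Lambda)=I,\qquad\Lambda=\zeta'(\mathbf P)+s\,ee^\top .\tag{3.2}$$

**Lemma 3.2.** *We have $\mathrm{dist}(\bar{\mathbf X}^\top\bar{\mathbf X},\mathcal P)\approx0$. Moreover, for $\mathbf P\in\mathcal P$,*
$$(\mathbf Q^{-1}+\Lambda)_{GG}=-(I+D),\qquad D:=\big(\zeta'(\mathbf Q)-\zeta'(\mathbf P)\big)_{GG}\succeq0.\tag{3.3}$$

*Proof.* Let $\mathbf A=\begin{pmatrix}0&\mathsf L\\\mathsf L^\top&-I\end{pmatrix}$ and
$$\mathbf F=\mathbf X^1\mathbf A-\nabla\mathsf H(\mathbf X^1)-\sqrt s\,(Y-\sqrt s\,\mathbf X^1e)e^\top .$$
The $G$ block of $\mathbf F$ vanishes identically. Its $X$ block is $-N^{-1}$ times the logarithmic gradient of the joint density in $X^1$, up to $o(1)$.

Integrate by parts in $X^1$ as in Lemma 3.1, using $\mathrm{tr}\,\nabla^2h\approx0$. This gives $\mathbf X^{1\top}\mathbf F\approx I+\mathbf E\mathbf A$ and $\mathbf X^{2\top}\mathbf F\approx0$. Lemma 3.1 gives
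$$\mathbf X^{1\top}\nabla\mathsf H(\mathbf X^1)\approx\mathbf Q\zeta'(\mathbf Q),\qquad\mathbf X^{2\top}\nabla\mathsf H(\mathbf X^1)\approx\mathbf P\zeta'(\mathbf Q)+(\mathbf Q-\mathbf P)\zeta'(\mathbf P).$$

The vector $Y-\sqrt s\,\mathbf X^ae$ is independent of $\mathbf X^a$. So the first relation becomes $\mathbf Q^{-1}=\mathbf A-\zeta'(\mathbf Q)$, which implies (3.3). The second becomes $\mathbf P\mathbf Q^{-1}\approx(\mathbf Q-\mathbf P)\Lambda$, which is (3.2) up to $o(1)$. ∎

### 3.2. A Barrier for the Potential

For a matrix $\Lambda\succeq0$, put $\chi(\Lambda)=(\mathbf Q^{-1}+\Lambda)^{-1}$ and $\mathbf P(\Lambda)=\mathbf Q-\chi(\Lambda)=\chi(\Lambda)\Lambda\mathbf Q$. Define
$$2\phi(\Lambda)=\log\det(I+\mathbf Q\Lambda)-\mathrm{Tr}\,\Lambda\chi(\Lambda)-\zeta(\mathbf P(\Lambda)).$$

**Lemma 3.3.** *If $\Lambda_0$ arises in (3.2) from an element of $\mathcal P$, then $\phi(\Lambda_0)\ge\Sigma$.*

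*Proof.* Let $0\preceq\Lambda\preceq\Lambda_0$. The matrix $\mathbf Q^{-1}+\Lambda$ has $n$ positive eigenvalues because $\mathbf Q^{-1}$ does, and $n$ negative eigenvalues by (3.3). So it is invertible.

The eigenvalues $\nu_i$ of $\mathbf Q\Lambda$ are those of $\Lambda^{1/2}\mathbf Q\Lambda^{1/2}$, and hence are real. Invertibility along the segment from $0$ to $\Lambda$ gives $\nu_i>-1$. Also
$$d\mathbf P=\chi\,d\Lambda\,\chi,\qquad2\,d\phi=\mathrm{Tr}\big[(\Lambda-\zeta'(\mathbf P))\,d\mathbf P\big].\tag{3.4}$$

By (3.4), the map $\mathbf P(\cdot)$ is order preserving. So the sequence $\Lambda_{m+1}=\zeta'(\mathbf P(\Lambda_m))$ decreases to a solution of $\Lambda=\zeta'(\mathbf P)$ with $\mathbf P=\chi\Lambda\mathbf Q$. This solution is zero, by two inductions.

- Suppose the columns $g_{j'}$ of $\mathbf P$ vanish for $j'>j$. Then the columns $x_i$ of $\Lambda$ vanish for $i\ge j$. Column $g_j$ of $\mathbf Q$ is supported on these $x_i$, so column $g_j$ of $\mathbf P$ vanishes. By downward induction, all $G$ columns of $\mathbf P$ and all $X$ columns of $\Lambda$ vanish.
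- Suppose the columns $x_{i'}$ of $\mathbf P$ vanish for $i'<i$. Then the columns $g_j$ of $\Lambda$ vanish for $j\le i$, so column $x_i$ of $\mathbf P$ vanishes.

Along the polygonal path through the $\Lambda_m$ we have $\zeta'(\mathbf P(\Lambda))\preceq\Lambda$. By (3.4), $\phi$ is nonincreasing along this path. The largest $\nu_i$ starts at a value at least $s\,e^\top\mathbf Qe\ge p-2$ and tends to $0$. Stop at a point $\Lambda$ where it equals $p-2$. There,
$$p\,\zeta(\mathbf P)=\mathrm{Tr}\,\mathbf P\zeta'(\mathbf P)\le\mathrm{Tr}\,\mathbf P\Lambda=\sum_i\frac{\nu_i^2}{1+\nu_i}.$$
Consequently $2\phi(\Lambda)\ge\sum_i\psi(\nu_i)$, where
$$\psi(\nu)=\log(1+\nu)-\frac{\nu+\nu^2/p}{1+\nu},\qquad\psi'(\nu)=\frac{\nu(p-2-\nu)}{p(1+\nu)^2}.$$
Finally, $\psi\ge0$ on $(-1,p-2]$ and $\psi(p-2)=2\Sigma$. ∎

### 3.3. Finishing the Proof

**Lemma 3.4.** *For each large $k$ there is an event $\mathcal E_k$, depending on $(T,X^1,\dots,X^k)$, which has probability $1-o(1)$ for posterior replicas. For $k$ independent runs on the same $T$, its probability is at most $e^{-N(k\Sigma-O(\log k))}$.*

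*Proof.* Constants in this proof may depend on the algorithm. Fix a deterministic matrix $\mathbf M=(M_X,M_G)$ with $\mathbf M^\top\mathbf M=\mathbf P\in\mathcal P$. Let $\chi=\mathbf Q-\mathbf P$, $\Delta=\chi_{XX}$ and $r=\chi_{XG}$. By (3.3) and block inversion, $\Delta$ is invertible and
$$K:=\mathbf P_{GG}+r^\top\Delta^{-1}r=(I+D)^{-1},\qquad|\det\chi|=\det\Delta/\det(I+D).$$

Put $\tilde{\mathbf X}^a=\big(X^a,\ M_G+(X^a-M_X)\Delta^{-1}r\big)$. Let $Z^a$ be the part of $W(\tilde{\mathbf X}^a)$ of degree at least two in $X^a-M_X$. Consider the relations
$$\mathbf M^\top\mathbf X^a=\mathbf X^{b\top}\mathbf X^a=\mathbf P\ \ (b\ne a),\qquad\mathbf X^{a\top}\mathbf X^a=\mathbf Q+\mathbf E,\qquad\langle T,Z^a\rangle=|Z^a|^2.\tag{3.5}$$
Under the Gram relations, the $Z^a$ are mutually orthogonal, and $\tilde{\mathbf X}^a$ has Gram matrix $\tilde{\mathbf Q}=\mathbf Q+\mathrm{diag}(0,K)$. Since $\zeta(\mathbf Q)=0$ and $DK=I-K$,
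$$|Z^a|^2=\zeta(\tilde{\mathbf Q})-\zeta(\mathbf P)-\mathrm{Tr}\,\zeta'(\mathbf P)(\tilde{\mathbf Q}-\mathbf P)=n-\mathrm{Tr}K-\zeta(\mathbf P)-\mathrm{Tr}\,\zeta'(\mathbf P)\chi=:\mathsf v .$$

Let $\mathcal E_k$ be the event that (3.5) holds up to $k^{-9}$ for some $\mathbf M$ in a fixed $k^{-10}$-net of such matrices. The net has $e^{O(N\log k)}$ elements.

*Posterior replicas.* Choose $\mathbf M$ near $\bar{\mathbf X}$, using Lemma 3.2. Only the last relation in (3.5) needs proof. By (3.1), each occurrence of $\bar{\mathbf X}$ in $\langle T,Z^a\rangle$ may be replaced by a fresh replica, so Lemma 3.1 applies. Every term of $Z^a$ has two factors built from $X^a-\bar X$. These kill all terms of that lemma except the one for replica $a$. Thus $\langle T,Z^a\rangle\approx\langle W(\mathbf X^a),Z^a\rangle\approx|Z^a|^2$.

*Independent runs.* For fixed $\mathbf M$, the probability of the approximate relations (3.5) is
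$$\int(N/2\pi)^{knN/2}\,\mathbb E_T\Big[1_{(3.5)}\,e^{-\frac N2\sum_a|G^a|^2}\Big]\,dX^1\cdots dX^k .$$
Let $\Pi$ project onto the span of the columns of $\mathbf M,X^1,\dots,X^k$. Up to factors $e^{O(N)}$, uniformly in $k$, we have the following four bounds.

1. The allowed matrices $X^a$ have normalized volume at most $(e^n\det\Delta)^{kN/2}$.
2. Projecting $G^a$ onto the span of $\mathbf M$ and $X^a$ shows that $e^{-\frac N2\sum|\Pi G^a|^2}\le e^{-kN\,\mathrm{Tr}K/2}$ on the event.
3. The Gaussian variable $\sum_a\langle T,Z^a\rangle$ reaches the required value with probability at most $e^{-kN\mathsf v/2}$.
4. The matrix $(\Pi^\perp G^a)_a$ is independent of that variable. Its rows are independent centered Gaussians with covariance $N^{-1}\big(b\,\xi'(X^{a\top}X^{a'})\,b^\top\big)_{a,a'}$. This is at least $N^{-1}(I_k\otimes D-O(k^{-8}))$. Hence $\mathbb E\,e^{-\frac N2\sum|\Pi^\perp G^a|^2}\le\det(I+D)^{-kN/2}$.

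The product of these bounds is $e^{kN\theta}$, where
$$2\theta=\log|\det\chi|+\zeta(\mathbf P)+\mathrm{Tr}\,\zeta'(\mathbf P)\chi=-2\phi(\Lambda)-s\,e^\top\chi e .$$
Since $e^\top\chi e\ge0$, Lemma 3.3 gives $\theta\le-\Sigma$. A union bound over the net completes the proof. ∎

*Proof of Theorem 1.2.* Suppose that along a subsequence the output is within $2\delta$ of $\mathcal B$ with probability at least $\alpha>0$. Restrict to $|\mathbf X|=O(1)$, and divide these runs into cells according to the nearest point of $\mathcal B$. With probability at least $\alpha/2-o(1)$, the cell of $X$ has conditional probability at least $\alpha/(2|\mathcal B|)$ given $T$.

With high probability, the log-likelihood of $\mathcal Y$ varies by $O_p(\delta N)+o(N)$ over this cell. So for $\delta$ small depending only on $(p,\varepsilon)$,
$$\ell(X):=\frac{\mathsf p(\mathcal Y\mid T,X)}{\mathsf p(\mathcal Y\mid T)}\le e^{N(\Sigma-\varepsilon/2)}$$
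with probability at least $\alpha/3$. By Jensen's inequality, this holds for all $k$ replicas at once with probability at least $(\alpha/3)^k$.

The law of the replicas has density $\prod_a\ell(X^a)$ relative to runs that are independent of each other and of $\mathcal Y$ given $T$. Lemma 3.4 therefore gives
$$(\alpha/3)^k-o(1)\le e^{-N(k\varepsilon/2-O(\log k))}.$$
This is false when $k$ is large and $N\to\infty$. ∎

## 4. Proof of Proposition 1.4

Theorem 1.2 controls the entropy of the choice of state. We also need the entropy within a state. For a probability measure $\pi=fe^{N\beta h}dx$, let $\mathcal I(\pi)=\int|\nabla_{\rm sp}\log f|^2d\pi$.

**Lemma 4.1.** *For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for large $N$ and $T\in\mathcal G$. If $\pi$ is supported on $\{|h-E_{\rm th}|\le\eta\}$ and $\mathcal I(\pi)\le\eta N^2$, then*
$$\int\log f\,d\pi\le-N(f_*-\varepsilon).$$

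*Proof.* It suffices to treat sequences with $\eta=o(1)$. Fix $\rho\ge0$. Let $x_0\sim\pi$ and $Y=\rho x_0+\sqrt\rho\,g$, with $g\sim\mathcal N(0,I/N)$. The posterior $\pi_Y$ is proportional to $fe^{N(\beta h+\langle Y,\cdot\rangle)}$. Its Fisher information relative to the Gibbs measure with field $Y$ therefore has mean $\mathcal I(\pi)=o(N^2)$.

Run the dynamics with field $Y$ from $x_0$. We may restrict to $|Y|=O(1)$. By (G1) and the Bakry–Émery estimate [BGL14], the Fisher information grows by at most a factor $e^{O(t)}$ in time $t$. Hence, for some $\tau_N\to\infty$, two things hold on $[0,2\tau_N]$, on average over $Y$:

- the expectations of $1$-Lipschitz functions change by $o(1)$;
- the relative entropy drops by $o(N)$.

By reversibility, this entropy drop is the relative entropy between two path laws. One is the true law. The other samples the endpoint from its true law and then runs Langevin dynamics backward. The second law satisfies (2.5). So for each $k$, with probability $1-o(1)$ there is no $k$-irregular time.

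Thus limit paths at $\tau_N$ are calm, with $\mu=1+p\beta E_{\rm th}+\rho$. Let $q_\rho\ge q_*$ solve $p\beta(E(q_\rho)-E_{\rm th})=\rho$. By Jensen's inequality and Lemma 2.4, for fixed $u$,
$$\mathbb E\big|\mathbb E[x_0\mid Y]\big|^2\le\mathbb E|\Phi_u(x_{\tau_N})|^2+o(1)=C(2u)+o(1).$$
Letting $u\to\infty$, the minimum mean square error for estimating $x_0$ is at least $1-q_\rho-o(1)$. The I-MMSE formula [GSV05] gives
$$\liminf_N\frac2NI(x_0;Y)\ge\int_0^\rho(1-q_{\rho'})\,d\rho'=\log\big(\rho(1-q_*)\big)-\beta^2v_*+o_{\rho\to\infty}(1).$$

A law on $\mathbb S$ with Fisher information $\mathcal J$ relative to $dx$ has relative entropy at most $\frac{N-1}2\log\big(1+\frac{\mathcal J}{(N-1)(N-2)}\big)$ [BGL14, §6.8]. For $\pi_Y$ we have $\mathbb E\mathcal J\le N^2(\rho+O(1))$. Since $\mathrm{KL}(\pi\|dx)=\mathbb E\,\mathrm{KL}(\pi_Y\|dx)-I(x_0;Y)$, letting $\rho\to\infty$ gives
$$\limsup_NN^{-1}\mathrm{KL}(\pi\|dx)\le-\tfrac12\log(1-q_*)+\tfrac12\beta^2v_*=\beta E_{\rm th}-f_* .$$
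Finally, $\int\log f\,d\pi=\mathrm{KL}(\pi\|dx)-N\beta\int h\,d\pi$. ∎

*Proof of Proposition 1.4.* Let $\eta_1$ be given by Lemma 4.1 for $\varepsilon=c/9$. Choose $\eta$ small in terms of $(c,\eta_1)$, and then $L$ large. We discard events of total probability $O(\alpha)$, which suffices.

*Choice of time.* There is a bounded time $a$ such that, with probability at least $1-\alpha$, all of $[a,a+2L]$ is $(\eta,L)$-settled. Otherwise, on some slowly growing horizons, a positive fraction of windows would contain unsettled times with positive probability. This contradicts Lemma 2.5.

Let $\pi_\ell=f_\ell e^{N\beta h}dx$ be the law of $x_{a+\ell}$ given $(T,x_a)$. Girsanov's theorem, applied relative to spherical Brownian motion, shows that $\pi_1$ has relative entropy $O(N)$. The entropy dissipates at rate $\mathcal I(\pi_\ell)/N$. So some $\ell\in[1,L]$ satisfies $\mathbb E\,1_{\mathcal G}\mathcal I(\pi_\ell)=O(N^2/L)$. Put $t_1=a+\ell$.

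By Lemma 2.2(b) and (2.7), $q_{t_1}$ is as close to $q_*$ as we wish when $\eta$ is small. Hence $x_{t_1}\in A_c$ and $|h(x_{t_1})-E_{\rm th}|\le\eta_1/2$.

*Density within a state.* Let $\psi$ be a Lipschitz cutoff in the two variables $h$ and $N^{-1}\log f_\ell$. Take it equal to $1$ where $|h-E_{\rm th}|\le\eta_1/2$ and $N^{-1}\log f_\ell\ge c/4-f_*$. Take it supported where $|h-E_{\rm th}|\le\eta_1$ and $N^{-1}\log f_\ell\ge c/8-f_*$.

By Markov's inequality we may assume $\mathcal I(\pi_\ell)=O(N^2/(\alpha L))$. If $\int\psi^2d\pi_\ell\ge\alpha$, then the normalization of $\psi^2\pi_\ell$ has Fisher information $O(N^2/(\alpha^2L))$. For large $L$ this contradicts Lemma 4.1. So outside probability $O(\alpha)$,
$$f_\ell(x_{t_1})\le e^{N(c/4-f_*)}.\tag{4.1}$$

*Weight of a state.* Since $t_1+L$ is settled,
$$|\Phi_L(x_a)-\Phi_L(x_{t_1})|\le\eta.\tag{4.2}$$
Call a point *heavy* if its $2\eta$-ball has mass more than $e^{-N(\Sigma-c/4)}$ under the law of $\Phi_L(x_a)$ given $T$. The heavy points are covered by $e^{N(\Sigma-c/4)}$ balls of radius $4\eta$. Also $|\Phi_L(x_a)|\ge1/2$, because $q_*>1/2$. By Theorem 1.2 and Lemma 2.2(b), we may assume that $\Phi_L(x_a)$ is not heavy.

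Let $\mathcal E$ be the event that $\mathcal G$, (4.1) and (4.2) hold, that $x_{t_1}\in A_c$, and that $\Phi_L(x_a)$ is not heavy. For a fixed value of $x_{t_1}$, the admissible $x_a$ have conditional probability at most $e^{-N(\Sigma-c/4)}$ given $T$. Integrating (4.1) over them proves the proposition. ∎

## 5. Proof of Proposition 1.5 via Invariant Subspaces

### 5.1. Exploring from a Threshold State

We explore $T$ by sequential Gaussian conditioning, as in [Bol14]. Define a set of *labels* recursively. The *leaves* are $1$, $2$ and countably many *seeds*. For each multiset $\alpha$ of $p-1$ labels there is a further label $\alpha^+$. Enumerate the labels by $\mathbb N$ so that $\alpha^+$ follows the elements of $\alpha$, and $3=\{1,\dots,1\}^+$.

Given nonparallel $\sigma,x\in\mathbb S$, build orthonormal vectors $e_j$ by the Gram–Schmidt process. Use $\sigma$ and $x$ at labels $1$ and $2$. At a seed, use an independent $\mathcal N(0,I/N)$ vector. At $\alpha^+$, use $T[e_\alpha]$, where $e_\alpha$ is the normalized symmetric product of the $e_i$ with $i\in\alpha$.

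Let $Q$ be the part of $(\sqrt{q_*}e_1+\sqrt{1-q_*}e_2)^{\otimes p}$ of degree at least two in $e_2$, so that $|Q|^2=v_*$. Define
$$T_0=\sum_\alpha e_{\alpha\cup\{\alpha^+\}},\qquad T_*=T_0-e_{\{1,\dots,1,3\}}+E_\infty e_1^{\otimes p}+\beta Q .$$
On $\ell^2$ we have $\langle T_0,y^{\otimes p}\rangle=\sqrt p\,\langle y,Uy^{\otimes(p-1)}\rangle$, where $U:e_\alpha\mapsto e_{\alpha^+}$ is an isometry.

**Lemma 5.1.** *(a) For all $y\in\ell^2$, we have $\langle T_*,y^{\otimes p}\rangle\le E_\infty|y|^p$.*

*(b) Let $\hat h(y)=\langle T_0+Z,y^{\otimes p}\rangle$ with $Z\in\mathrm{Sym}^p\ell^2$. Suppose $|y_n|=1$ and $\nabla\hat h(y_n)-\lambda y_n\to0$, where $\lambda>2\omega(1)$. Then $(y_n)$ has a convergent subsequence.*

*Proof.* (a) By homogeneity and continuity we may assume $|y_1|=1$. Give label $1$ level $-1$ and label $2$ level $0$. Give the seeds and label $3$ level $1$. Every other $\alpha^+$ has level one more than the largest level in $\alpha$.

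Let $u_k$ be the squared norm of the part of $y$ on levels at most $k$. By Cauchy–Schwarz, the first two terms of $T_*$ contribute at most
$$\sum_{k\ge0}\sqrt{(u_{k+1}-u_k)\big(\xi'(u_k)-\xi'(u_{k-1})\big)}.$$
For $b\ge1$ let $\tilde\omega(u)=\omega(\max(u,b))$. By the AM–GM inequality, the $k$-th summand is at most $\frac12\int_{u_k}^{u_{k+1}}\tilde\omega+\frac12\int_{u_{k-1}}^{u_k}\omega^2/\tilde\omega$. Since $\int_1^{|y|^2}\omega=E_\infty(|y|^p-1)$, we obtain
$$\langle T_*,y^{\otimes p}\rangle-E_\infty|y|^p\le\beta\langle Q,y^{\otimes p}\rangle-\frac12y_2^2\,\omega(b)+\int_1^b\frac{(\omega(b)-\omega(u))^2}{2\omega(b)}\,du .$$

Put $\rho=q_*/(1-q_*)\ge p-2$ and $t=|y_2|/\sqrt\rho$. Choose $b=(1+t)^2$, and let $\Delta(u)=(1+t)^{p-2}-(1+u)^{p-2}$. Since $\beta q_*^{p/2}=\rho/\omega(1)$, the first two terms on the right total at most
$$-\rho\,\omega(1)\int_0^t\Delta(u)(t-u)\,du .$$
The third term equals
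$$\omega(1)\int_0^t\frac{\Delta(u)^2(1+u)}{(1+t)^{p-2}}\,du\le(p-2)\,\omega(1)\int_0^t\Delta(u)(t-u)\,du .$$
The sum is therefore nonpositive.

(b) Give the $i$-th leaf weight $i$, and give $\alpha^+$ the total weight of $\alpha$. Let $\Gamma_\theta$ multiply each coordinate by $e^{-\theta\cdot\text{weight}}$. This operator is compact for $\theta>0$. With $d=p-1$, it satisfies $\Gamma_\theta U=U\Gamma_\theta^{\otimes d}$.

If the claim fails, a subsequence converges weakly to a vector of norm less than $1$. Then for each small $r>0$ there are $\theta_n\to0$ such that $u_n=(1-\Gamma_{\theta_n})y_n$ satisfies $\langle y_n,u_n\rangle=r^2$. We have $u_n\to0$ weakly, so $Z$ contributes $o(1)$ to $\langle\nabla\hat h(y_n),u_n\rangle$.

On $d$-tensors, let $A=1-\Gamma_{\theta_n}^{\otimes d}$, and let $B$ be the sum of $1-\Gamma_{\theta_n}$ over the $d$ slots. Testing the equation against $u_n$ gives
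$$\lambda r^2=\sqrt p\,\big\langle U^*y_n,(A+B)y_n^{\otimes d}\big\rangle+o(1).$$
The operators $A$ and $B$ are diagonal, with $A\le B\le dA$. Hence $(A+B)^2/A\le4B+d(B-A)$. Moreover
$$\langle U^*y_n,AU^*y_n\rangle\le r^2,\qquad\langle y_n^{\otimes d},By_n^{\otimes d}\rangle=dr^2,\qquad\langle y_n^{\otimes d},(B-A)y_n^{\otimes d}\rangle\le d^2r^4 .$$
Cauchy–Schwarz now gives $\lambda^2\le4pd+pd^3r^2$. This is false for small $r$. ∎

**Lemma 5.2.** *We have $\lim_{\eta\to0}\limsup_NN^{-1}\log\mathbb M(x_0\in A_\eta)\le0$.*

*Moreover, for each $\kappa>0$ there are $\eta>0$ and $T$-dependent sets $B_\kappa\subset A_\eta$ such that $\mathbb M(x_0\in B_\kappa)$ is exponentially small and the following holds. For any sequences $T\in\mathcal G$ and $x\in A_\eta\setminus B_\kappa$, there is a closed subspace $\mathcal K\subset\mathcal H$ containing $x$ with these properties.*

- **(K1)** $\nabla h(\mathcal K)\subset\mathcal K$.
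- **(K2)** $\langle w,\nabla^2h(y)w\rangle\le2\omega(|y|^2)|w|^2$ *for all $y\in\mathcal K$ and $w\perp\mathcal K$.*
- **(K3)** $h(y)\le(E_\infty+\kappa)|y|^p$ *for all $y\in\mathcal K$.*
- **(K4)** *For $g,r>0$ there are $\delta>0$ and a finite set $S\subset\mathcal K$ as follows. If $y\in\mathcal K$, $\frac12\le|y|\le2$, and $|\nabla h(y)-\lambda y|\le\delta$ for some $\lambda\ge2\omega(|y|^2)+g$, then $\mathrm{dist}(y,S)\le r$.*

*Proof.* *The exploration.* Fix $\sigma$ and $x$ independent of $T$, and let $V_j=\mathrm{span}(e_1,\dots,e_j)$. Step $j=\alpha^+$ reveals only the projection of $T$ onto $\mathrm{Sym}(e_\alpha\otimes V_{j-1}^\perp)$. This subspace is determined by the earlier steps and is orthogonal to the subspaces revealed before.

It follows that the coordinates of $T|_{V_n}$ are independent, with the following laws.

- The coordinate at $\alpha\cup\{j\}$ with $j=\alpha^+$ is $N^{-1/2}$ times a chi variable with $N-j+1$ degrees of freedom.
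- The coordinate at $\alpha\cup\{j\}$ with $j>\alpha^+$ is zero.
- Every other coordinate is $\mathcal N(0,1/N)$.

Let $\mathrm{Bad}_n$ be the event that $(T-T_*)|_{V_n}$ has Euclidean norm greater than $\kappa$. These events increase with $n$.

*A first moment.* Let $\eta=\delta^2$. We write $\lesssim$ for inequality up to a factor $e^{N\epsilon}$, where $\epsilon\to0$ as $N\to\infty$ and then $\delta\to0$.

Take $\sigma_0\in\mathcal T_\eta$, with spherical Hessian $H_0$. Consider the points $\sigma=\sqrt{1-|u|^2}\,\sigma_0+u$ with $u\perp\sigma_0$ and $\langle u,(H_0^2+\sqrt\delta)u\rangle\le\delta^2$. They satisfy $|u|\le\delta^{3/4}$, and by Taylor expansion,
$$|h(\sigma)-E_\infty|\le\delta^{1/3},\qquad|\nabla_{\rm sp}h(\sigma)|\le\delta(1+\delta^{1/3}).\tag{5.1}$$
By (G2), the spectrum of $H_0$ is close to a semicircle on $[-4\omega(1),0]$. The integral of $\log|t|$ against this law is $\log\omega(1)+\frac12$. So these points have measure $\mathsf V\gtrsim\big(\delta^2/(ep(p-1))\big)^{N/2}$. On the other hand, for fixed $\sigma$,
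$$\mathbb P[(5.1)]\lesssim(e\delta^2/p)^{N/2}e^{-NE_\infty^2/2}\lesssim\mathsf V\,e^{N\Sigma}.\tag{5.2}$$

For $x\in A_\eta$, we can therefore bound the constant $1$ by $\mathsf V^{-1}$ times the measure of those $\sigma$ satisfying (5.1) and $|\langle\sigma,x\rangle-\sqrt{q_*}|\le\delta^{1/3}$. Given $\sigma$, the points $x$ with this overlap have measure $\lesssim(1-q_*)^{N/2}$. For such pairs,
$$h(x)=q_*^{p/2}E_\infty+\langle T,Q\rangle+O(\delta^{1/3}).$$
The variable $\langle T,Q\rangle$ is independent of the event (5.1), and $\mathbb Ee^{N\beta\langle T,Q\rangle}=e^{N\beta^2v_*/2}$. Multiplying these estimates gives $\mathbb M(x_0\in A_\eta)\lesssim1$.

Tilting by $e^{N\beta\langle T,Q\rangle}$ shifts $T$ by $\beta Q$ and does not change the $e_j$. The event (5.1) involves only the coordinates at $\{1,\dots,1,j\}$ for $j\le3$. It makes them agree with those of $T_*$ up to $O(\delta^{1/3})$. So under the tilted and conditioned law, $\mathrm{Bad}_n$ has probability at most $e^{-N\kappa^2/4}$ when $\delta$ is small and $N\ge N(n)$.

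Let $c_0=\kappa^2/16$. Let $B^{(n)}$ be the set of $x\in A_\eta$ such that, for every $\sigma$, the probability of $\mathrm{Bad}_n$ over the seeds exceeds $e^{-c_0N}$. Inserting this probability into the calculation above gives $\mathbb M(x_0\in B^{(n)})\le e^{-c_0N}$ for $\delta\le\delta(\kappa)$. Take $B_\kappa=B^{(n(N))}$, with $n(N)\to\infty$ slowly enough.

*Adding the outliers.* For $x\in A_\eta\setminus B_\kappa$, fix $\sigma$ for which $\mathrm{Bad}_{n(N)}$ has probability at most $e^{-c_0N}$ over the seeds. We choose the seeds one at a time. After $i$ choices, the conditional probability of this event will be at most $e^{-c_iN}$, where $c_i=c_0/8^i$.

Let $y\in\mathcal H$ be a rational combination of the $e_j$ constructed so far. By (G3), the spectrum of $\nabla^2h(y)$ above $2\omega(|y|^2)$ consists of isolated eigenvalues of finite multiplicity. Let $v$ be a unit eigenvector for one of them.

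Shift the next Gaussian seed $g$ by $\theta v$, where $\theta^2=c_i/2$. The likelihood ratio has second moment $e^{N\theta^2}$. By Cauchy–Schwarz, the bad event now has probability at most $e^{-c_iN/4}$. By Markov's inequality, we can fix $g$ so that its conditional probability is at most $e^{-c_{i+1}N}$ and, in $\mathcal H$, $g$ is orthogonal to the eigenspace of $v$. Arrange these countably many tasks so that every $y$, and every vector in an eigenbasis of its outliers, is eventually treated.

Let $\mathcal K$ be the closed span of the $e_j$ in $\mathcal H$. It contains $x$, the seeds, and every $T[e_\alpha]$, which gives (K1). So $\mathcal K$ is invariant under $\nabla^2h(y)$ for $y\in\mathcal K$, and under its spectral projections. Projecting the seed $g+\theta v$ shows that $v\in\mathcal K$. This gives (K2) by density.

Each $\mathrm{Bad}_n$ depends on finitely many seeds, and so it does not occur. Thus $T|_{\mathcal K}=T_*+Z$ with $|Z|\le\kappa$, and Lemma 5.1(a) gives (K3).

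If (K4) failed, there would be an $r$-separated sequence of approximate solutions with errors tending to zero. After normalization this contradicts Lemma 5.1(b). ∎

### 5.2. Wells Cannot Leave the Subspace

Fix $\gamma>0$. Constants in this subsection may depend on $\gamma$, but not on $\mathcal K$, $\eta$ or $L$. For $q\ge q_*+\gamma$ we have $z(q)\le\bar z:=z(q_*+\gamma)<1$, and
$$\lambda(q)-2\beta\omega(q)=\frac{(1-z(q))^2}{1-q}\ge g_0:=(1-\bar z)^2.\tag{5.3}$$

**Lemma 5.3.** *Let $\eta$ be small. Suppose that in a limit path the time $t$ is $(\eta,L)$-settled and $q_t\ge q_*+\gamma$. Then $|c_t-x_t^a|=O(\eta)$ for all $a\le t-L$.*

*Proof.* Put $w=c_t-x_t^a$. Test the gradient equation for $c_t$ against $w$, and expand $\nabla h$ around $x_t^a$. The orthogonality in Lemma 2.3, together with (2.4), gives
$$\lambda(q_t)|w|^2\le\big(2\beta\omega(q_t)+O(\eta)\big)|w|^2+\eta|w|+O(|w|^3).$$
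By (5.3), $|w|$ is either $O(\eta)$ or at least a positive constant. It is continuous in $a$ and vanishes at $a=t-L$, so the first alternative always holds. ∎

In a limit path defined on $\mathbb R$, the map $a\mapsto x_t^a$ has orthogonal increments. Hence $m_t=\lim_{a\to-\infty}x_t^a$ exists.

**Lemma 5.4.** *Let $r$ and $\eta$ be small, and let $\mathcal K$ satisfy (K1) and (K2). Suppose every $t\le t_*$ is $(\eta,L)$-settled, with $q_t\ge q_*+\gamma$ and $\mathrm{dist}(c_t,\mathcal K)\le2r$. Then $m_t\in\mathcal K$ for all $t\in\mathbb R$.*

*Proof.* Let $t\le t_*$ and $u\le t-L$. By Lemmas 2.3 and 5.3,
$$C(t,u)=\langle x^u_t,x_u\rangle=\langle m_t,m_u\rangle+O(\eta).\tag{5.4}$$
In particular $|\xi''(C(t,u))|\le\omega(q_t)\omega(q_u)+O(\eta)$.

*The response is integrable.* Fix $a$. Put $\mathsf S(t)=\int_a^t|R(t,u)|\,du$ and $\chi_t=1-q_t$. By (2.1),
$$\mathsf S'(t)\le1-\mu_t\mathsf S(t)+\beta^2\int_a^t|\xi''(C(t,u))R(t,u)|\,\mathsf S(u)\,du.\tag{5.5}$$
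Fix a small constant $\theta\gg\eta$, and suppose $\mathsf S(u)\le\chi_u+\theta$ for all $u\le t$.

By (2.6) and settledness, the range $u\ge t-L$ contributes at most $(\mu_t-1/\chi_t)(\chi_t+\theta)+O(\eta)$ to the last term of (5.5). On the remaining range, $|R(t,\cdot)|$ has mass at most $\theta+\eta$. By (5.4), this range contributes at most $\theta\bar z^2/\chi_t+O(\theta^2+\eta)$. Therefore
$$\mathsf S'(t)\le\mu_t\big(\chi_t+\theta-\mathsf S(t)\big)-\theta(1-\bar z^2)+O(\theta^2+\eta).$$
On $[a,a+L]$ we have $\mathsf S\le\chi+\eta$, and $\chi$ varies by at most $\eta$ on unit intervals. Integrating over the preceding unit interval shows that $\mathsf S(t)$ cannot reach $\chi_t+\theta$ at any $t\le t_*$.

Hence $\int_{-\infty}^t|R(t,u)|\,du\le2$ for $t\le t_*$. For $t>t_*$, split the integral in (5.5) at $t_*$. The resulting inequality is linear in $\mathsf S$, so $\int_{-\infty}^t|R(t,u)|\,du$ is locally bounded on $\mathbb R$.

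*Contraction.* By dominated convergence, $m$ satisfies (2.2) with $a=-\infty$. For $t\le t_*$, the memory kernel in this equation has total variation at most $\mu_t-\lambda(q_t)+O(\eta)$. This follows from settledness on $[t-L,t]$ and from (5.4) before that.

Let $w_t$ be the component of $m_t$ orthogonal to $\mathcal K$, and let $\bar w=\sup_{t\le t_*}|w_t|=O(r+\eta)$. By (K1) and (K2),
$$\langle w_t,\nabla h(m_t)\rangle\le\big(2\omega(q_t)+O(r+\eta)\big)|w_t|^2 .$$
Using (5.3), we obtain for $t\le t_*$ and a constant $C_1$,
$$\frac d{dt}|w_t|\le C_1(\bar w-|w_t|)-\frac{g_0}2\,\bar w .$$
Integrating from $-\infty$ gives $\bar w-|w_t|\ge g_0\bar w/(2C_1)$ for all $t\le t_*$. So $\bar w=0$. For $t>t_*$, (K1) and Gronwall's inequality give $w_t=0$. ∎

### 5.3. Finishing the Proof

*Proof of Proposition 1.5.* Suppose the proposition fails. Then along a subsequence there are $c_N\to0$ for which the displayed event has $\mathbb M$-mass at least $e^{-o(N)}$. By Lemma 5.2, we may assume $\mathbb M(x_0\in A_{c_N})\le e^{o(N)}$. Use the horizon $t_N^*=e^{c_NN}+N$.

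By diagonalization, we can choose a sequence of realizations in this event with the following properties.

1. It is typical, and for each $k$ it has boundedly many $k$-irregular times.
2. For each rational $\kappa$ and large $N$, it avoids $B_\kappa$ at integer times.
3. For each $k$ and large $N$, no $k$-irregular time is followed by an integer time at which $x_t\in A_{\eta_k}$.

Property 2 uses stationarity of $\mathbb M$. In property 3, we choose $\eta_k$ so small that the exceptional event has exponentially small mass, using (2.5) and Lemma 5.2.

**Claim.** Every calm limit path has $q=q_*$.

The claim gives a contradiction as follows. There are calm integer times after $e^{c_NN}$. By the claim and (2.7), at these times $x_t\in A_{\eta_k}$ for each fixed $k$. By property 3, there are no earlier irregular times. So the limit path at the time where $|h(x_t)-E_{\rm th}|>\varepsilon$ is calm. By the claim, its energy is $E_{\rm th}$, which is impossible.

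To prove the claim, suppose the limit path at integer times $t_1$ is calm with $q>q_*$. Choose a rational $\kappa>0$ with
$$\tfrac12E_\infty\big(z(q)+z(q)^{-1}\big)\ge E_\infty+3\kappa .$$
Take $\eta<E(q)-E_{\rm th}$ small enough for Lemma 5.2. Let $t_0$ be the last integer time before $t_1$ with $x_{t_0}\in A_\eta$. It exists because $x_0\in A_\eta$, and $t_1-t_0\to\infty$. Let $\mathcal K$ be the subspace associated with $x_{t_0}$.

By (2.7), there is $\gamma>0$ such that $q_t\ge q_*+2\gamma$ at every $(\gamma,L)$-settled integer time in $(t_0,t_1]$. We now choose the remaining parameters in order.

- Take $r$ small enough for Lemma 5.4, and small compared with $\kappa$.
- Take $S$ and $\delta$ from (K4), for the gap $g_0/(2\beta)$ and the radius $r/2$. Represent the points of $S$ by sequences in $\mathbb R^N$.
- Take $\eta'$ small compared with $\gamma$, $r$ and $\delta$, and take an integer $L\ge L_0(\eta')$.

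Let $t_2$ be the first $(\eta',L)$-settled integer time in $[t_0+L,t_1]$ with $\mathrm{dist}(c_{t_2},S)>r$. It exists because $t_1$ qualifies, by (2.7) and (K3). There are two cases.

*Case 1: $t_2-t_0$ is bounded.* In the limit path at $t_0$, equation (2.2) starts from $x_{t_0}\in\mathcal K$. By (K1) and Gronwall's inequality, $x^{t_0}_{t_2}\in\mathcal K$.

*Case 2: $t_2-t_0\to\infty$.* Consider the limit path at $t_2$. By Lemma 2.5, all sufficiently negative times in it are settled. By the choices of $t_0$ and $t_2$, they satisfy the hypotheses of Lemma 5.4. Hence $m_{t_2}\in\mathcal K$.

In both cases, Lemma 5.3 places $c_{t_2}$ within $O(\eta')$ of a point $y\in\mathcal K$. By settledness and (5.3), $y$ satisfies the hypothesis of (K4). Therefore $\mathrm{dist}(c_{t_2},S)\le r/2+O(\eta')<r$, contradicting the choice of $t_2$. ∎

## 6. Deferred Proofs

*Proof of Proposition 2.1.* (G1) is the standard net bound.

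For fixed $a_i$, compress the $M_i$ to the orthogonal complement of the vectors involved. The compressions are jointly GOE, with covariances $p(p-1)\langle\mathrm{Sym}\,a_i,a_j\rangle$. So (G2) holds pointwise by asymptotic freeness [Voi91]. On the convex set (G1), each normalized trace is $O(N^{-1/2})$-Lipschitz in $T$. Gaussian concentration, applied to a Lipschitz extension, bounds fixed deviations by $e^{-cN^2}$. This beats a net of size $e^{O(N)}$.

For (G3), the probability that $k$ eigenvalues of a GOE matrix exceed the edge by $\varepsilon$ is at most $e^{-kc(\varepsilon)N}$ for large $N$ [ABČ13]. For large $k$ this also beats a net, as in [Sub21]. A diagonal choice over the parameters defines $\mathcal G_N$. ∎

*Proof of Lemma 2.2.* (a) Couple $x$ and $\tilde x$ using the same $B$. Their equations differ by an $O(1/N)$ drift and by the martingale $\sqrt{2/N}\int x_t\langle x_t,dB_t\rangle$. The quadratic variation of this martingale has trace $2\tau/N$. So its norm exceeds a fixed level with exponentially small probability.

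By Gronwall's inequality, the two paths are then close. The map from $B$ to $\tilde x$ is $O_\tau(N^{-1/2})$-Lipschitz, and Gaussian concentration gives the claim.

(b) On (G1), $\tilde x$ and $\Phi_u$ are also $O(1)$-Lipschitz in $(T,x_0)$ over bounded times. Concentration and equicontinuity give the first assertion.

We may thus replace $\mu_t$ by its deterministic limit. The Euler scheme then becomes a first-order algorithm. Averaging many independent continuations from time $t$ approximates $\Phi_u(x_t)$.

Finally, [HS23, Theorem 1 and Corollary 1.8] state that any $O(1)$-Lipschitz map from $T$ to the unit ball has energy at most $E_\infty+o_{\mathbb P}(1)$. Apply this, for fixed $(x_0,B)$, to a Kirszbraun extension of $\Phi_u(\tilde x_t)$, divided by its limiting norm and projected to the ball. If that norm is zero, the claim is trivial. ∎

*Proof of Lemma 2.3.* We apply typicality, at rational times, to the following functionals: the modulus of continuity, $\mu$, $C$, $R$, and the inner products of $x_t^s$ with the vectors mentioned below. All are Lipschitz near the sphere. The first gives continuity of the limit path, which extends each statement to real times.

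Under the dynamics $\tilde x$ started from $x_a$, the vector $w=x_t^s-x_t^a$ has mean zero. So its inner product with a bounded vector known at time $a$ is $o(1)$. Applying this to $x_u^{a'}$ and $\nabla h(x_t^a)$ gives the orthogonality statements. Applying it to the top eigenvectors of $\nabla^2h(x_t^a)$, and using (G3), gives (2.4).

By (G1), the time-ordered series for $J$ converges uniformly. Applying (G2) termwise to $\mathrm{tr}(\nabla^2h(x_t)J(t,s))$ gives (2.1).

For (2.2) and (2.3), take $a=0$. Let $\tilde x^1,\dots,\tilde x^{p-1}$ start from $x_0$, driven by Brownian motions with pairwise correlation $\theta\in[0,1]$. Put $C_\theta(t,s)=\mathbb E\langle\tilde x^1_t,\tilde x^2_s\rangle$. This interpolates between $C^a$ at $\theta=0$ and $C$ at $\theta=1$.

The Jacobian of the drift is $\beta\nabla^2h-\mu$ plus a bounded rank-one matrix. Inside normalized traces, the derivative of $\tilde x^i_t$ in the noise at time $u$ may therefore be replaced by $\sqrt{2/N}\,J^i(t,u)$. Gaussian interpolation gives
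$$\partial_\theta C_\theta(t,s)=2\int_0^s\mathbb E\,\mathrm{tr}\big(J^1(t,u)^\top J^2(s,u)\big)\,du+o(1).\tag{6.1}$$
Since $J^2(s,u)=I+O(s)$, this proves (2.3).

Similarly, let $v$ be a unit vector and $M=M(v\otimes\tilde x_t^3\otimes\dots\otimes\tilde x_t^{p-1})$. Then
$$\partial_\theta\,\mathbb E\,pT[v,\tilde x^1_t,\dots,\tilde x_t^{p-1}]=(p-2)\int_0^t\mathbb E\,\mathrm{tr}\big(MJ^2(t,u)J^1(t,u)^\top\big)\,du+o(1).$$
By (G2), $M$ pairs with a Hessian at some time $s$ in either $J^1$ or $J^2$. The two choices contribute equally. A pairing in $J^2$ contributes
$$\beta\,p(p-1)\,\langle v,\tilde x^2_s\rangle\,C_\theta(t,s)^{p-3}\,R(t,s)\,\mathrm{tr}\big(J^2(s,u)J^1(t,u)^\top\big).$$
All the scalar factors concentrate. By (6.1), the derivative therefore equals
$$\beta\int_0^t\partial_\theta\big[\xi''(C_\theta(t,s))\big]R(t,s)\langle v,x_s^a\rangle\,ds+o(1),$$
uniformly in $v$. Integrating over $\theta$ evaluates $\mathbb E\nabla h(\tilde x_t)-\nabla h(x_t^a)$. Taking expectations in the equation for $\tilde x$ gives (2.2). ∎

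*Proof of Corollary 1.3.* Consider the points whose $\delta$-ball has conditional mass more than $e^{-N(\Sigma-\varepsilon)}$. They are covered by $e^{N(\Sigma-\varepsilon)}$ balls of radius $2\delta$. Theorem 1.2 gives the upper bound.

For the lower bound, take a maximal $\delta/4$-separated subset of $\mathcal T_\eta$. When $\eta$ is small, the ellipsoids built around its points in the proof of Lemma 5.2 are disjoint. By (5.2) and Markov's inequality, the subset has at most $e^{N(\Sigma+\varepsilon/2)}$ points with high probability.

The balls of radius $\delta/2$ around these points cover the $\eta$-neighborhood of $\mathcal T_\eta$. Those of conditional mass less than $e^{-N(\Sigma+\varepsilon)}$ carry total mass $o(1)$. So with high probability $x$ lies in one of the others, which gives the lower bound. ∎
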